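# Flow lines and power-law bounds for increasing subsequences of all skew Brownian permutons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the longest increasing subsequence of $n$ points sampled from the skew Brownian permuton $\mu_{\rho,q}$. For every $(\rho,q)\in(-1,1)\times(0,1)$ we show that its length lies between constant multiples of $n^{\alpha_-}$ and $n^{\alpha_+}$, with explicit exponents $\frac12<\alpha_-\le\alpha_+<1$. Both exponents equal $1-q/\pi+O(q^2)$ as $q\to0$, whatever the value of $\rho$. The proof treats the piles of patience sorting as a family of imaginary geometry flow lines issued from different boundary points. We construct a function of the boundary lengths between these points whose drift has a definite sign, apart from one term that is comparable to the effect of sampling a new point.

## 1 Introduction

The longest increasing subsequence (LIS) of a uniform permutation of size $n$ has length of order $\sqrt n$. Many constrained random permutations belong to other universality classes, described by the skew Brownian permutons $\mu_{\rho,q}$ of Borga [Bor23]. These include the limits of Baxter, semi-Baxter and strong-Baxter permutations [BM22, Bor22]. They also arise by comparing the orders in which two space-filling Schramm–Loewner evolution (SLE) curves of one imaginary geometry visit a Liouville quantum gravity (LQG) sphere.

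The growth of the LIS is well understood in the degenerate case $\rho=1$, where the permuton is built from a single tree. Power-law bounds were proved in [BDG24], and the exponent was found in [ABBDS25]. For $\rho<1$ the tree recursion is lost. The LIS is sublinear by [BGS22], and the survey [BFW26] records that only an upper bound is known for general parameters. In particular, it has been open whether the LIS exceeds $\sqrt n$ by a power of $n$ for all parameters.

In this paper we prove that it does, and we give explicit power-law bounds on both sides in the whole range. The bounds identify the first-order behavior of the exponent at $q=0$. They do not determine the exponent for general parameters.

We recall the model in Section 1.1 and state the results in Section 1.2. Section 1.3 describes the method, and Section 1.4 discusses related work.

### 1.1 Definition of the skew Brownian permuton

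Fix $\rho\in(-1,1)$ and $q\in(0,1)$. Let $(L,R)$ be a Brownian excursion of duration one in the quadrant, with unit variances and correlation $\rho$. For $u\in(0,1)$ let $Z^{(u)}$ solve
$$
dZ_t=1_{Z_t>0}\,dR_t-1_{Z_t\le0}\,dL_t+(2q-1)\,d\ell_t,\qquad Z_u=0, \tag{1.1}
$$
where $\ell$ is the symmetric local time of $Z$ at $0$. Write $u\prec t$ if $u<t$ and $Z^{(u)}_t<0$.

Let $t_1<\dots<t_n$ be the order statistics of $n$ independent uniform points of $[0,1]$. The permutation $\sigma_n$ sampled from $\mu_{\rho,q}$ is determined by the rule that, for $i<j$, we have $\sigma_n(i)<\sigma_n(j)$ if and only if $t_i\prec t_j$ [Bor23]. Thus $\mathrm{LIS}(\sigma_n)$ is the length of the longest $\prec$-chain among the $t_i$. Decreasing subsequences are covered by replacing $q$ with $1-q$.

### 1.2 Power-law bounds for all parameters

Set $\xi_0=\frac q{1-q}$ and $w_0=\sqrt{1+2\rho\xi_0+\xi_0^2}$, and define
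$$
c_1=\frac{\xi_0}{2w_0},\qquad c_2=\frac{\xi_0+\rho}{w_0},\qquad c_3=-\rho,\qquad c_4=\frac{\xi_0}2,\qquad A(c)=\frac{\pi}{\pi+2\arcsin c}.
$$
The function $A$ is a decreasing bijection from $(0,1)$ to $(\frac12,1)$. Let
$$
(\alpha_-,\alpha_+)=
\begin{cases}
\big(A(c_2\wedge c_4),\,A(c_1\vee c_3)\big)&\text{if }\xi_0\ge-2\rho\quad\text{(thin regime)},\\[2pt]
\big(A(c_1\wedge c_3),\,A(c_2\vee c_4)\big)&\text{if }\xi_0\le-2\rho\quad\text{(thick regime)}.
\end{cases}\tag{1.2}
$$

**Theorem 1.1.** *For every $(\rho,q)\in(-1,1)\times(0,1)$ we have $\frac12<\alpha_-\le\alpha_+<1$. There is a constant $C=C(\rho,q)$ such that for all $n\ge1$ and $K\ge1$,*
$$
\mathbb P\big[\mathrm{LIS}(\sigma_n)\le n^{\alpha_-}/K\big]\le Ce^{-K/C}
\qquad\text{and}\qquad
\mathbb E[\mathrm{LIS}(\sigma_n)]\le Cn^{\alpha_+}.
$$

Here are some values, rounded outward.

| $(\rho,q)$ | $\alpha_-$ | $\alpha_+$ |
|---|---|---|
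| $(-\cos\frac\pi5,\frac12)$, semi-Baxter | $5/8$ | $3/4$ |
| $(0,\frac12)$ | $3/4$ | $0.813$ |
| $(-\frac12,\frac14)$ | $0.892$ | $0.904$ |
| $(0,\frac14)$ | $0.903$ | $0.909$ |
| $(0,\frac1{10})$ | $0.9658$ | $0.9661$ |

The bounds determine the behavior of the exponent near two edges of the parameter range.

**Corollary 1.2.** *As $q\to0$, uniformly in $\rho$,*
$$\alpha_\pm=1-\frac q\pi+O(q^2).$$
*For fixed $q\ge\frac23$, both $\alpha_--\frac12$ and $\alpha_+-\frac12$ are of order $\sqrt{1+\rho}$ as $\rho\to-1$.*

On the curve $\xi_0=-2\rho$ separating the two regimes, the four numbers $c_i$ coincide. There Theorem 1.1 gives $\mathrm{LIS}(\sigma_n)$ up to constants, with no logarithmic correction. This curve contains the Baxter and strong-Baxter parameters, for which exact solvability was anticipated in [BG25, BFW26].

### 1.3 Flow lines from multiple boundary points

Our setting resembles that of Ang, Sun and Yu [ASY22]. They show that flow lines issued from several boundary points of a quantum disk cut it into quantum triangles, which are independent given their side lengths. They also show that this class of surfaces is preserved when a further piece is welded on. A whole family of flow lines can therefore be followed through its boundary lengths.

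Patience sorting produces such a family. In the mating of trees [DMS21], $Z^{(u)}_t$ is the signed boundary length from the tip of the space-filling curve at time $t$ to the point where the flow line started at time $u$ enters the unexplored surface [GHS16, Bor23]. We keep one flow line for each pile. Reading more of the permutation welds a further piece to the explored surface, and this acts on the boundary lengths as a Markov process.

We attach to the lengths a capacity $\Phi$, defined through an independent stable process of index $\beta$. Its drift consists of a source term, a loss at the tip, and two nonnegative bilinear terms with explicit coefficients. The loss is comparable to the gain from sampling a new point. Whenever the two coefficients have the same sign, we obtain a one-sided bound with exponent $1/(2\beta)$. All proofs are carried out in the boundary length coordinates and use no formula from Liouville conformal field theory.

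The names of the regimes come from LQG. Write $\rho=-\cos\frac{\pi\gamma^2}4$, and let $W$ be the weight of the quantum wedge formed by the successors of a typical point. The $p$–$\theta$ relation [ASY25] reads $\xi_0=\sin(\frac{\pi W}2+\frac{\pi\gamma^2}4)/\sin\frac{\pi W}2$. So the thin regime is $W\le\gamma^2/2$, and $A(c_2)=1/(2-W)$ there. This dictionary is not used in the proofs.

### 1.4 Perspectives and related work

- (Directed distances in planar maps.) Borga and Gwynne [BG25] found the exponent $3/4$ for longest directed paths in bipolar-oriented triangulations. They showed that the Busemann function converges to a stable subordinator on one side and a symmetric stable process on the other; see also [BGW26]. The shape of our test process is taken from their result. For general parameters it is only a test object, and we do not claim that it is a Busemann function.
- (Hammersley's process.) Viewing patience sorting as a particle system goes back to Hammersley and to Aldous and Diaconis [AD95]. Here the particles also move between insertions.
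- (The exact exponent.) Off the curve $\xi_0=-2\rho$, no choice of $\beta$ makes both coefficients in Lemma 4.2 vanish. A sharp result would need a different test process.

## 2 Patience sorting with flow lines: definition and basic properties

In this section we replace the excursion by a Brownian motion and introduce the particle system. Constants implicit in $\lesssim$ and $\asymp$ may depend on $\rho$, $q$ and the test parameters of Section 3. They never depend on $n$ or on the configuration of particles.

### 2.1 The flow

From now on $\mathbf B=(L,R)$ is a Brownian motion from the origin with unit variances and correlation $\rho$. By [Bor23], equation (1.1) has a pathwise unique strong solution. On compact subintervals of $(0,1)$, the solution driven by the excursion is the same measurable function of the increments of the driving path. A solution started away from $0$ is defined by following $R$ or $-L$ until it hits $0$.

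By uniqueness, solutions that meet stay together. Hence finitely many solutions keep their order and form a strong Markov process. Each is a skew Brownian motion of parameter $q$ [HS81], so its density at time $t$ is $O(t^{-1/2})$. Tanaka's formula gives
$$
dZ^+=1_{Z>0}\,dR+q\,d\ell,\qquad dZ^-=1_{Z\le0}\,dL+(1-q)\,d\ell. \tag{2.1}
$$

Let $\tau_1<\tau_2<\cdots$ be an independent Poisson process of rate $\lambda$. Let $\Lambda_n$ be the length of the longest chain among $\tau_1,\dots,\tau_n$, and set $m_n=\mathbb E\Lambda_n$. By Brownian scaling, the law of $\Lambda_n$ does not depend on $\lambda$. It is also the law of the longest chain among $n$ uniform points of any interval.

**Lemma 2.1.** *We have $\mathbb P[\Lambda_n\ge j+k]\le\mathbb P[\Lambda_n\ge j]\,\mathbb P[\Lambda_n\ge k]$. Moreover $\mathbb E\Lambda_n^2\lesssim m_n^2$ and $\mathbb P[\Lambda_n\le m_n/K]\le Ce^{-K/C}$.*

*Proof.* Stop at the first point that completes a chain of length $j$. If $\Lambda_n\ge j+k$, the next $n$ points contain a chain of length $k$, and their order is independent of the past. This gives the first claim. Since $\mathbb P[\Lambda_n\ge2m_n]\le\frac12$, the second follows.

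By the Paley–Zygmund inequality, $\mathbb P[\Lambda_n\ge m_n/2]\ge\varepsilon_0>0$ for all $n$. For $k\le n$, subadditivity gives $m_n\le2k\,m_{\lfloor n/k\rfloor}$. Using $k$ independent blocks of $\lfloor n/k\rfloor$ points, we get $\mathbb P[\Lambda_n<m_n/4k]\le(1-\varepsilon_0)^k$. For $k>n$ this event is empty. ∎

**Lemma 2.2.** *Let $\alpha\in(0,1)$. If $m_n\lesssim n^\alpha$, then $\mathbb E[\mathrm{LIS}(\sigma_n)]\lesssim n^\alpha$. If $m_n\gtrsim n^\alpha$, then $\mathbb P[\mathrm{LIS}(\sigma_n)\le n^\alpha/K]\le Ce^{-K/C}$.*

*Proof.* A linear map turns the excursion into a standard Brownian excursion in a cone. Let $H$ be the positive harmonic function of the cone that vanishes on its boundary, let $\nu$ be its degree, and set $\mathfrak e_s(x)=s^{-1-\nu}H(x)e^{-|x|^2/2s}$. Up to a constant, the law of the excursion on $[s,t]$ is that of a Brownian motion with initial density $\mathfrak e_s$, killed on leaving the cone and weighted by $\mathfrak e_{1-t}$ at its endpoint; see [DW20].

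Let $s\le\frac14$, and let $d$ be the total increment over $[s,2s]$. The increments on $[s,2s]$ then have density at most
$$C\int\mathfrak e_s(x)|x+d|^\nu dx\lesssim(1+|d|/\sqrt s)^\nu$$
with respect to Brownian increments. These densities are bounded in $L^2$. The same holds on $[1-2s,1-s]$.

Cover $(0,1)$ by these intervals $I$, with $s=2^{-j}$ and $j\ge2$. Let $n_I$ be the number of sample points in $I$. By Cauchy–Schwarz, Lemma 2.1 and Jensen's inequality,
$$\mathbb E[\mathrm{LIS}(\sigma_n)]\lesssim\sum_I\mathbb E[m_{n_I}]\lesssim\sum_I(n|I|)^\alpha\lesssim n^\alpha .$$
For the second claim we may assume $K\le n$. The interval $[\frac14,\frac12]$ contains at least $n/8$ points except with probability $e^{-n/C}$. Cauchy–Schwarz and Lemma 2.1, applied to this interval, give the claim. ∎

### 2.2 The particle system

A *configuration* is a vector $z=(z_0\le z_1\le\dots\le z_N)$ with $N\ge0$. Put $z_{N+1}=\infty$. We say that $z$ has *type* $k\in\{0,\dots,N\}$ if $z_k<0<z_{k+1}$, and we then write
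$$a=-z_k,\qquad b=z_{k+1}.$$
Let $z^*$ be obtained by replacing $z_{k+1}$ with $0$. If $k=N$, this adds a particle.

Start from a single particle $z_0(0)<0$, and let $\zeta$ be the time at which it hits $0$. Move all particles by (1.1). At each time $\tau_j<\zeta$, replace $z$ with $z^*$.

**Lemma 2.3.** *If $\tau_n<\zeta$, then $N=\Lambda_n$ just after time $\tau_n$.*

*Proof.* We claim that for $i\ge1$, $z_i(t)$ is the minimum of $Z^{(\tau_j)}_t$ over the points $\tau_j\le t$ that end a chain of length $i$. The flow preserves this property because it preserves order. A point arriving at a configuration of type $k$ ends chains of lengths $1,\dots,k+1$ and no longer ones. Its flow line starts at $0$, so only the minimum with index $k+1$ changes. ∎

## 3 The capacity of a configuration

In this section we define the capacity, prove that it is continuously differentiable, and estimate its increase under $z\mapsto z^*$.

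### 3.1 Definition and regularity

A *test triple* is $(\varrho,\xi,c)\in(-1,1)\times(0,\infty)\times(0,1)$. Define
$$w=\sqrt{1+2\varrho\xi+\xi^2},\qquad \beta=\tfrac1\pi\arccos(-c)\in(\tfrac12,1),\qquad \eta=2-\tfrac1\beta\in(0,1),$$
so that $A(c)=\frac1{2\beta}=1-\frac\eta2$. Set
$$d_+=2w(\xi+\varrho-cw),\qquad d_-=w(\xi-2cw).$$

**Definition 3.1.** The triple is *lower* if $\varrho\le\rho$, $\xi\ge\xi_0$ and $d_\pm\le0$. It is *upper* if $\varrho\ge\rho$, $\xi\le\xi_0$ and $d_\pm\ge0$.

Let $\Pi$ be the measure on $(0,\infty)$ with tail $\bar\Pi(y)=y^{-\beta}/\Gamma(1-\beta)$. Let $S,S',S''$ be independent subordinators with Lévy measure $\Pi$ and Laplace exponent $s^\beta$. Put $V_a=S'_{wa}-S''_{\xi a}$ and $\underline V_a=\inf_{[0,a]}V$. We use the following classical facts; see [Ber96, Chapter VIII] and [Zol86].

- **(S1)** $\mathbb P[S_a\ge t]\asymp1\wedge at^{-\beta}$, and the density of $S_1$ is $O(t^{-1-\beta})$.
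- **(S2)** $V_1$ has a bounded density, which differs from the Lévy density of $V$ by $O(|y|^{-1-2\beta})$.
- **(S3)** The processes $V$ and $-S$ first pass below a given negative level by a jump.
- **(S4)** For $y\le1$ we have $\mathbb P[\underline V_1>-y]\asymp y^\kappa$, where $\kappa\in(0,\beta)$ solves $w\sin\pi\kappa=\xi\sin\pi(\beta-\kappa)$. In particular, $\kappa=2\beta-1$ when $d_-=0$.

Let $\omega(x)=S_x$ for $x\ge0$ and $\omega(x)=V_{-x}$ for $x<0$. Set $J(x)=\inf_{[x,\infty)}\omega$.

**Definition 3.2.** The *capacity* of a configuration is
$$\Phi(z)=\mathbb E\Big[\max_{0\le i\le N}\big(i-J(z_i)+J(z_0)\big)\Big].$$

Since $J$ is nondecreasing, $0\le\Phi\le N$. Let $\mathfrak s(x)=x^+-\xi x^-$.

**Lemma 3.3.** *For fixed $N$, the function $\Phi$ is continuously differentiable in the coordinates $\mathfrak s(z_i)$ on the closed cone of configurations, with bounded gradient. It is nonincreasing in $z_i$ for $i\ge1$.*

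*Proof.* Let $\mathbf N$ be the law of $m+\omega$, where $m$ is sampled from Lebesgue measure. Under $\mathbf N$, the value at any fixed point has Lebesgue law and is independent of the increments. Let $E_i$ be the event that the path is at least $i$ on $[z_i,\infty)$. Then $\Phi(z)=\mathbf N[E_0\setminus\bigcap_{i\ge1}E_i]$.

Suppose the particles are distinct, and move $z_i$ from $x$ to $x'>x$ without meeting another particle. The paths that are affected are those whose last visit to $(-\infty,i)$ ends in $[x,x']$. For $i\ge1$, such a path is lost if it satisfies all the other events $E_j$. For $i=0$, it is gained if it violates one of them.

By (S3), applied from right to left, this last visit ends with a jump. The upward jumps of $\omega$ form a Poisson process of intensity $d\mathfrak s(x)\,\Pi(dy)$. Mecke's formula therefore gives
$$
\frac{\partial\Phi}{\partial\mathfrak s(z_i)}=-\mathbb E\int_{\mathsf a_i\wedge i}^{i}\bar\Pi(\mathsf b_i-y)\,dy\quad(i\ge1),\qquad
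\frac{\partial\Phi}{\partial\mathfrak s(z_0)}=\mathbb E\int_{\omega(z_0)-J(z_0)}^{\mathsf b_0}\bar\Pi(y)\,dy,
$$
where
$$
\mathsf a_i=\max_{j<i}\Big(j+\omega(z_i)-\inf_{[z_j,z_i]}\omega\Big)\ge i-1,\qquad
\mathsf b_i=\max_{j\ge i}\big(j+\omega(z_i)-J(z_j)\big)\ge i .
$$
Each integral is at most $\int_0^N\bar\Pi<\infty$. Since $\omega$ has no fixed discontinuities, bounded convergence shows that $\Phi$ and these expectations are continuous on the closed cone. ∎

### 3.2 The gain from a new point

Let $z$ have type $k$. For $y\ge0$ define
$$
u(y)=\mathbb P\Big[\max_{i\le k}(i-J(z_i))\le k+y\Big],\qquad v(y)=\mathbb P\Big[\max_{i>k}(i-J(z_i))\le k+y\Big].
$$
The two maxima are independent, and the first is at least $k$. Replacing $z$ with $z^*$ replaces the overall maximum $M$ with $M\vee(k+1)$. Hence
$$
\Delta(z):=\Phi(z^*)-\Phi(z)=\int_0^1u(y)v(y)\,dy\le1. \tag{3.1}
$$
We put $\Delta(z)=0$ if $z$ has no type.

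For nondecreasing $g:[0,\infty)\to[0,\infty]$ let $h_g(y)=\mathbb P[y+V_r+g(r)\ge0\text{ for all }r\ge0]$. Then $u=h_g$, where $g(r)=\#\{i\le k:|z_i|<r\}$ for $r\le|z_0|$ and $g(r)=\infty$ for $r>|z_0|$. Set $\tilde u=h_{g(1+\cdot)}$, so that $\tilde u\ge u$.

**Lemma 3.4.** *The following hold.*

1. $\mathbb E[\tilde u(1+S_1)]\lesssim u(\frac12)$.
2. $\Delta(z)\asymp u(1)v(0)$.
3. *If $z$ and $z'$ have the same size and type, and $\max_i|z_i-z_i'|\le8$, then $\Delta(z)/(b\wedge1)\asymp\Delta(z')/(b'\wedge1)$.*

*Proof.* If two nonnegative random variables have comparable tails, then any nonnegative nondecreasing function of them has comparable means. We use this repeatedly.

(1) On the event $\{S''_\xi\le\frac12\}$, the process $\frac12+V$ is nonnegative on $[0,1]$, and $\frac12+V_1\ge S'_w$. Hence $u(\frac12)\gtrsim\mathbb E[\tilde u(S_w)]\asymp\mathbb E[\tilde u(1+S_1)]$. This argument applies to any nondecreasing $g$. In particular,
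$$h_g(1)\le h_{g(1+\cdot)}(1)\lesssim h_g(\tfrac12). \tag{3.2}$$

(2) By (3.1) and (3.2), $\Delta\ge\frac12u(\frac12)v(0)\gtrsim u(1)v(0)$. If $k=N$, then $v=1$ and the converse is clear. Otherwise $v(y)=\mathbb E[\phi(y+S_b)]$, where
$$\phi(y)=\mathbb P\big[y+S_{z_{k+j}-b}\ge j\text{ for }1\le j\le N-k\big].$$
The function $\phi$ is nondecreasing and vanishes below $1$. For $t\ge1$ and $y\in(0,1)$, (S1) gives $\mathbb P[S_b\ge t-y]\lesssim(1-y)^{-\beta}\,\mathbb P[S_b\ge t]$. So $v(y)\lesssim(1-y)^{-\beta}v(0)$, and $\Delta\lesssim u(1)v(0)$.

(3) The barrier $g'$ of $z'$ satisfies $g'\le g(8+\cdot)$. By (3.2) and symmetry, the values $u(1)$ for $z$ and $z'$ are comparable. If $k<N$, let $v^{[d]}(z)=\mathbb E[\phi(S_{b+d})]$. This is the value of $v(0)$ after moving all positive particles to the right by $d$. By (S1), $v(0)\asymp(b\wedge1)v^{[1]}(z)$ and $v^{[9]}(z)\asymp v^{[1]}(z)$. By monotonicity, $v^{[1]}(z')\le v^{[9]}(z)$. Exchanging $z$ and $z'$ and using (2) finishes the proof. ∎

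## 4 The drift of the capacity

In this section the particles move by (1.1), without insertions, from an arbitrary configuration with $z_0<0$. We prove the following.

**Proposition 4.1.** *There are constants $\vartheta_0,C>0$ such that the following holds for all $t\ge0$. For a lower triple,*
$$\mathbb E\,\Phi(z(t\wedge\zeta))-\Phi(z)\ge\mathbb E\int_0^{t\wedge\zeta}\big(\vartheta_0|z_0|^{-\eta}-C(a\wedge1)^{-\eta}\Delta\big)\,ds.$$
*For an upper triple,*
$$\mathbb E\,\Phi(z(t\wedge\zeta))-\Phi(z)\le\mathbb E\int_0^{t\wedge\zeta}\big(\vartheta_0|z_0|^{-\eta}-C^{-1}\Delta\big)\,ds.$$
*The integrands are evaluated at $z(s)$.*

Section 4.1 contains the main identity and Section 4.2 estimates its boundary term. The proposition is proved in Section 4.3.

### 4.1 An identity for the killed stable process

Functions on $(0,\infty)$ are extended by zero, and $\langle\cdot,\cdot\rangle$ denotes the integral of a product over $(0,\infty)$. Set
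$$P_af(y)=\mathbb E[f(y+V_a);\,y+\underline V_a>0],\qquad \mathcal S_\pm\psi(y)=\int\big(\psi(y\pm x)-\psi(y)\big)\Pi(dx),$$
and let $\mathcal A=w\mathcal S_-+\xi\mathcal S_+$. If $f$ is bounded, and $\psi$ is integrable and of bounded variation on $(0,\infty)$, then
$$\partial_a\langle P_af,\psi\rangle=\langle P_af,\mathcal A\psi\rangle. \tag{4.1}$$
For $\psi\in C_c^\infty(0,\infty)$ this is Dynkin's formula for the dual process $-V$. The general case follows by approximating $\psi$ in $L^1$ with bounded variation, since $\|\psi(\cdot\pm x)-\psi\|_1=O(x\wedge1)$ and $\beta<1$.

Let $\mathscr F$ be the class of nondecreasing $f:(0,\infty)\to[0,1]$ with $1-f(y)=O(y^{-\beta})$. It is preserved by $P_a$, locally uniformly in $a$. Let $\mathscr V$ be the space of smooth functions on $[0,\infty)$ that decay exponentially together with all their derivatives. It contains $e_r(y)=e^{-ry}$. For $f\in\mathscr F$ and $v\in\mathscr V$, define a distribution in the variable $a>0$ by
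$$T_f(v)=\partial_a^2\langle P_af,v\rangle+2\varrho\,\partial_a\langle P_af,\mathcal S_+v\rangle+\langle P_af,\mathcal S_+^2v\rangle .$$
We extend $T_f$ linearly to $\mathscr V+\mathbb R$ by setting
$$T_f(1)=\theta_f:=w\,\partial_a\langle1-P_af,\bar\Pi\rangle .$$
The last pairing is finite because $2\beta>1$. Finally, let
$$\mathcal E_\pm(u,v)=\int_{\mathbb R_\pm}\mathcal S_+u\;\mathcal S_+v\,dy .$$
Both forms are nonnegative when $u$ and $v$ are nonnegative and nondecreasing.

**Lemma 4.2.** *Let $f\in\mathscr F$ and $u=P_af$. As $r\to0$, both $\partial_a^2\langle u,e_r\rangle$ and $T_f(e_r)$ converge to $\theta_f$. For $v\in\mathscr V+\mathbb R$,*
$$T_f(v)=v(0)\,\theta_f+d_+\mathcal E_+\big(u,v-v(0)\big)+d_-\mathcal E_-\big(u,v-v(0)\big). \tag{4.2}$$

*Proof. Step 1: the limit $r\to0$.* By scaling, $\mathcal Ae_r(y)=r^\beta(\mathcal Ae_1)(ry)$. We have $|\mathcal Ae_1(y)|\lesssim y^{-\beta}$, and $\mathcal Ae_1(y)\sim-w\bar\Pi(y)$ as $y\downarrow0$. So (4.1) and dominated convergence give
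$$\partial_a^2\langle u,e_r\rangle=-\partial_a\langle1-u,\mathcal Ae_r\rangle\to\theta_f .$$
On $(0,\infty)$ we have $\mathcal S_+e_r=-r^\beta e_r$. The other two terms of $T_f(e_r)$ are therefore $2\varrho\,\partial_a(r^\beta\langle1-u,e_r\rangle)$ and $r^{2\beta}\langle u,e_r\rangle$. Both are $O(r^{2\beta-1})$ as distributions.

*Step 2: $v\in\mathscr V$ with $v(0)=0$.* The extension of $v$ by zero has an integrable derivative of bounded variation. Hence $\mathcal S_\pm v$ and $\psi=(\mathcal A+2\varrho\mathcal S_+)v$ lie in $W^{1,1}(\mathbb R)$. Applying (4.1) twice,
$$T_f(v)=\langle u,\mathcal A(\psi1_{(0,\infty)})+\mathcal S_+^2v\rangle=\langle u,\mathcal A\psi+\mathcal S_+^2v\rangle-\langle u,\mathcal A(\psi1_{(-\infty,0)})\rangle. \tag{4.3}$$
The Fourier multipliers of $\mathcal S_\pm$ are $-|t|^\beta e^{\mp i\pi\beta\,\mathrm{sgn}(t)/2}$, so $\mathcal S_-^2+\mathcal S_+^2=-2c\,\mathcal S_-\mathcal S_+$. By the definition of $w$,
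$$\mathcal A\psi+\mathcal S_+^2v=\big(w^2\mathcal S_-^2+2w(\xi+\varrho)\mathcal S_-\mathcal S_++w^2\mathcal S_+^2\big)v=d_+\,\mathcal S_-\mathcal S_+v .$$
The operators $\mathcal S_\pm$ are adjoint on the line. Fubini's theorem applies because $u$ is bounded and monotone, and $\mathcal S_+v$ is bounded and integrable. So the first pairing on the right of (4.3) equals $d_+(\mathcal E_++\mathcal E_-)(u,v)$.

On $(-\infty,0)$ we have $\mathcal S_-v=0$, so $\psi=(\xi+2\varrho)\mathcal S_+v$ there. Only the part $w\mathcal S_-$ of $\mathcal A$ carries a function supported in $(-\infty,0)$ to the positive axis. Thus the second pairing equals $w(\xi+2\varrho)\mathcal E_-(u,v)$. Since $d_+-w(\xi+2\varrho)=d_-$, we obtain (4.2).

*Step 3: general $v$.* By linearity it remains to treat $v=1-e_1$. Apply Step 2 to $e_r-e_1$ and let $r\to0$. The left side converges by Step 1.

The term $\mathcal E_-$ converges monotonically. Its limit is finite because the integrand is $O(|y|^{-\beta}\wedge|y|^{-2\beta})$. The term $\mathcal E_+$ converges because
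$$|\mathcal E_+(u,e_r)|\le r^\beta\int_0^\infty\mathcal S_+u\,dy=r^\beta\langle1-u,\bar\Pi\rangle\to0. \qquad∎$$

### 4.2 The boundary term

Let $z$ have type $k$. We vary $a$ by translating all negative particles together, and we vary $b$ by translating all positive particles together. By the Markov property of $V$, the function $u$ of Section 3.2 is $P_af$, where $f\in\mathscr F$ does not depend on $(a,b)$.

**Lemma 4.3.** *We have $\theta_1(a)=2\vartheta_0a^{-\eta}$ for some $\vartheta_0>0$. For $f$ and $u$ as above, the following hold as distributions in $a$.*

1. *If $d_-\le0$, then $\theta_f\le C(a\wedge1)^{-\eta}u(1)$.*
2. *If $d_\pm\ge0$, then $\theta_f\ge C^{-1}u(1)$.*

*Proof.* We first consider $f=1_{[t,\infty)}$. Then $P_af$ is the distribution function of $\Xi=\max(-\underline V_a,\,t-V_a)$, so $\langle1-P_af,\bar\Pi\rangle=\mathbb E[\Xi^{1-\beta}]/\Gamma(2-\beta)$. Replace $(V_a,\underline V_a)$ with $a^{1/\beta}(V_1,\underline V_1)$, which has the same law, and differentiate in $a$. This gives
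$$\theta_f(a)=\frac{w}{\beta\,\Gamma(1-\beta)}\,a^{-\eta}\,\vartheta(ta^{-1/\beta}),$$
where
$$\vartheta(t)=\mathbb E\big[|\underline V_1|^{1-\beta};\,V_1-\underline V_1\ge t\big]-\mathbb E\big[V_1(t-V_1)^{-\beta};\,V_1-\underline V_1<t\big].$$
By (S1), (S2) and $2\beta>1$, both integrands are bounded in $L^1$ uniformly in $t$. This justifies the differentiation and shows that $\vartheta$ is bounded. Since $\vartheta(0)>0$, the formula for $\theta_1$ follows.

(1) Put $U=S'_w$ and $U'=S''_\xi$. Then $|\underline V_1|\le U'$ and $V_1-\underline V_1\le U$. For $t\ge1$ we get
$$\vartheta(t)\le\mathbb E[U'^{\,1-\beta}]\,\mathbb P[U\ge t]+t\,\mathbb E\big[(t+U'-U)^{-\beta};\,t\le U<t+U'\big]-\mathbb E\big[V_1(t-V_1)^{-\beta};\,V_1<t\big].$$
The first two terms are $O(t^{-\beta})$ by (S1). In the third, replace the density of $V_1$ with the Lévy density. By (S2), the error is at most
$$C\int\big(|y|^{-\beta}\wedge|y|^{-2\beta}\big)|t-y|^{-\beta}dy=O(t^{-\beta}).$$
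After this replacement, the third term, including its sign, equals
$$\frac{\beta\,t^{1-2\beta}}{\Gamma(1-\beta)}\Big(\xi\,\mathrm B(1-\beta,2\beta-1)-w\,\mathrm B(1-\beta,1-\beta)\Big),$$
where $\mathrm B$ is the beta function. The reflection formula gives $\mathrm B(1-\beta,1-\beta)=2c\,\mathrm B(1-\beta,2\beta-1)$. So this expression has the sign of $d_-$ and is nonpositive.

We conclude that $\vartheta(t)\le C\,\mathbb P[S_1\ge t]$ for all $t\ge0$. Every $f\in\mathscr F$ is a mixture of the functions $1_{[t,\infty)}$, so
$$\theta_f(a)\le Ca^{-\eta}\,\mathbb E[f(S_a)]. \tag{4.4}$$

Now take the function $f$ of the statement. If $a\le1$, then $f=h_{g(a+\cdot)}\le\tilde u$, and Lemma 3.4(1) gives the claim. If $a\ge1$, write $\theta_f(a)=\theta_{P_{a_0}f}(a-a_0)$ with $a-a_0\in(\frac12,1)$. Again $P_{a_0}f\le\tilde u$, and (4.4) applies.

(2) Apply (4.2) to $1-e_s$ and drop the term $\mathcal E_+$. This gives
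$$\theta_f\ge T_f(e_s)+d_-\mathcal E_-(u,1-e_s).$$
Since $\langle u,e_s\rangle\le1/s$, we have $T_f(e_s)=s^{2\beta}\langle u,e_s\rangle+o(1)$ as distributions when $s\to\infty$.

Suppose $d_->0$. The form $\mathcal E_-$ has a positive kernel, and $u\ge u(1)1_{[1,\infty)}$. So $\mathcal E_-(u,1-e_s)\gtrsim u(1)$ for $s\ge1$, which proves the claim.

Suppose $d_-=0$. The Markov property at time $1$, Harris's inequality and (S4) give, for $y\le1$,
$$u(y)\ge\mathbb P[\underline V_1>-y,\ V_1\ge1]\,\tilde u(1)\gtrsim y^{2\beta-1}u(1).$$
Hence $s^{2\beta}\langle u,e_s\rangle\gtrsim u(1)$ for $s\ge1$, and the claim follows again. ∎

### 4.3 Proof of Proposition 4.1

Let $h(z)$ denote the integrand in the statement. We treat a lower triple. For an upper triple, every inequality on the drift is reversed.

*Step 1: no particle at the origin.* While no particle is at $0$, the configuration moves as in Section 4.2, with $da=dL$ and $db=dR$. Its generator is $\mathcal L_\rho=\frac12(\partial_a^2+2\rho\,\partial_a\partial_b+\partial_b^2)$.

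Let $u_0=P_{|z_0|}1$, the distribution function of $-J(z_0)$. Splitting the maximum in Definition 3.2 at the index $k$ gives
$$\Phi=k+\int_0^\infty(u_0-u)\,dy+\langle u,1-v\rangle .$$
Here $u_0-u$ is integrable, $1-v\in\mathscr V$, and $\partial_bv=\mathcal S_+v$. By the first part of Lemma 4.2,
$$2\mathcal L_\varrho\Phi=\theta_1(|z_0|)-\theta_f+T_f(1-v)=\theta_1(|z_0|)-T_f(v).$$
The function $u$ is nonincreasing in $a$, and $v$ is nondecreasing in $b$. Thus $\partial_a\partial_b\Phi\ge0$, and so $\mathcal L_\rho\Phi\ge\mathcal L_\varrho\Phi$. Both $u$ and $v$ are nondecreasing in $y$, so (4.2) gives $T_f(v)\le v(0)\theta_f$. By Lemmas 4.3 and 3.4(2),
$$\mathcal L_\rho\Phi\ge h$$
as distributions in $(a,b)$.

Since $|h|\lesssim1+\sum_i|z_i|^{-\eta}$ and $\eta<1$, the process $h(z(s))$ lies in $L^p(ds\times\mathbb P)$ on bounded time intervals for some $p>1$. Mollifying in $(a,b)$ and applying Itô's formula, we see that $\Phi(z(t))-\int_0^th$ is a submartingale until some particle hits $0$.

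*Step 2: visits to the origin.* Here $N$ and $t$ are fixed, and constants may depend on them. Stop the process at time $t\wedge\zeta$ or when it leaves a large compact set, whichever comes first. Fix $\varepsilon>0$ and alternate two kinds of intervals: run until some particle is at $0$, then wait for time $\varepsilon^2$, and repeat. Step 1 applies on the intervals of the first kind.

A given particle vanishes in $[j\varepsilon^2,(j+1)\varepsilon^2]$ with probability $O((1+j)^{-1/2})$. So the expected number of intervals of the second kind is $O(1/\varepsilon)$. Their expected total length is $O(\varepsilon)$, so their contribution to $\mathbb E\int|h|$ tends to zero.

By (2.1), the process $\mathfrak s(z_i)$ is a martingale plus $(q-\xi(1-q))$ times the local time of $z_i$. This drift is nonpositive because $\xi\ge\xi_0$, and it vanishes for $i=0$ before $\zeta$. On an interval of the second kind, expand $\Phi$ to first order using Lemma 3.3. The linear term has nonnegative conditional mean. The remainder has conditional mean $o(\varepsilon)$, uniformly, because the gradient is uniformly continuous and the increments are $O(\varepsilon)$ in $L^2$. The total error is therefore $o(1)$.

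Let $\varepsilon\to0$, and then remove the compact set using $0\le\Phi\le N$. ∎

## 5 Proof of Theorem 1.1

In this section we prove the following proposition and deduce the results of Section 1.2.

**Proposition 5.1.** *For an upper triple, $m_n\lesssim n^{A(c)}$. For a lower triple, $m_n\gtrsim n^{A(c)}$.*

We use the freedom to choose the rate $\lambda$. Consider one step of the particle system, started from $z$ and stopped at $\zeta$. The step has an independent exponential duration. By Proposition 4.1 and (3.1), the expected change of $\Phi$ is at most
$$\mathbb E\int_0^\zeta e^{-\lambda t}\,(h+\lambda\Delta)(z(t))\,dt \tag{5.1}$$
for an upper triple, and at least (5.1) for a lower triple. In (5.1), $z(t)$ moves without insertions. Let $\Phi_n$ be the capacity of the system just after time $\tau_n\wedge\zeta$. The initial capacity is $0$.

### 5.1 The upper bound

Take $\lambda=1/C$, with $C$ from Proposition 4.1, so that $h+\lambda\Delta=\vartheta_0|z_0|^{-\eta}$. Summing (5.1) over $n$ steps and using the density bound for $z_0(t)$,
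$$\mathbb E\Phi_n\le\vartheta_0\,\mathbb E\int_0^{\tau_n}|z_0(t)|^{-\eta}dt\lesssim\mathbb E\big[\tau_n^{1-\eta/2}\big]\lesssim n^{A(c)}.$$

Start from $z_0(0)=-K\sqrt n$. Choose $K$ so that the event $E=\{\sup_{t\le\tau_n}|\mathbf B_t|\le K\sqrt n/2\}$ has probability at least $\frac34$ for all $n$. On $E$, the solutions started from $\pm K\sqrt n$ do not hit $0$. Hence $N=\Lambda_n$ by Lemma 2.3, and all particles stay in $[-2K\sqrt n,2K\sqrt n]$.

By self-similarity, $J(2K\sqrt n)-J(-2K\sqrt n)$ has a median of the form $C'n^{A(c)}$. Keeping only the indices $0$ and $N$ in Definition 3.2 gives $\Phi_n\ge\frac12(\Lambda_n-C'n^{A(c)})$ on $E$. By Markov's inequality, $\mathbb P[\Lambda_n\ge C''n^{A(c)}]\le\frac12$ for a large constant $C''$. The first claim of Lemma 2.1 then gives $m_n\lesssim n^{A(c)}$. ∎

### 5.2 The lower bound

The loss in Proposition 4.1 is singular when $a$ is small. The next lemma shows that the singularity is harmless after averaging in time.

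**Lemma 5.2.** *Let $\lambda=\delta^{-2}$, with $\delta$ small enough. For the motion without insertions, from any configuration,*
$$\mathbb E\int_0^\infty e^{-\lambda t}(a\wedge1)^{-\eta}\Delta\,dt\ \le\ C\delta^{1-\eta}\;\mathbb E\int_0^\infty e^{-\lambda t}\lambda\Delta\,dt,$$
*where $C$ does not depend on $\delta$.*

*Proof.* When $a>\delta$ we have $(a\wedge1)^{-\eta}\le\delta^{2-\eta}\lambda$. So we only need to treat the times with $a\le\delta$, and we may do so separately for each type $k$. Write $I_t=1_{z_k(t)<0<z_{k+1}(t)}$, $a_t=-z_k(t)$ and $b_t=z_{k+1}(t)$.

*Step 1: reduction to two particles.* Wait until $-\delta\le z_k\le0\le z_{k+1}$, then run until $\mathbf B$ has moved by distance $1$, and repeat. These runs are disjoint and cover all the relevant times.

During a run, a particle starting outside $[-1,1]$ moves by at most $1$. Any other particle stays between the solutions started from $\pm2$. So each particle moves by at most $4$. By Lemma 3.4(3), during a run $I_t\Delta$ is comparable to $I_t(b_t\wedge1)$ times a quantity determined at the start of the run.

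By (2.1), the processes $X_i=(1-q)z_i^+-qz_i^-$ are martingales. The gap $G=X_{k+1}-X_k\ge0$ satisfies
$$dG=I_t\big((1-q)\,dR+q\,dL\big),\qquad d\langle G\rangle\asymp I_t\,dt.$$
We put $G=\infty$ if $k=N$. Let $\sigma$ be the exit time of $\mathbf B$ from the unit disk. By the strong Markov property, it suffices to prove, when $0\le a_0\le\delta$ and $b_0\ge0$, that
$$\mathbb E\int_0^\sigma a_t^{-\eta}1_{a_t\le\delta}\,(b_t\wedge1)I_t\,dt\lesssim\delta^{1-\eta}(G_0\wedge1), \tag{5.2}$$
$$\lambda\,\mathbb E\int_0^\sigma e^{-\lambda t}(b_t\wedge1)I_t\,dt\gtrsim G_0\wedge1. \tag{5.3}$$

*Step 2: proof of (5.2).* Let $F(0)=F'(0)=0$ and $F''(x)=|x|^{-\eta}1_{-\delta\le x<0}$. Up to time $\sigma$, both $|F(X_k)|$ and $|F'(X_k)|$ are $O(\delta^{1-\eta})$. The integrand in (5.2) is at most $C(G\wedge1)F''(X_k)$.

If $G_0\ge1$, Itô's formula for $F(X_k)$ gives (5.2). If $G_0<1$, then $G$ is bounded up to time $\sigma$, so $\mathbb E\int_0^\sigma I_t\,dt\lesssim\mathbb EG_\sigma^2\lesssim G_0$. Itô's formula for $G\,F(X_k)$ then gives
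$$\mathbb E\int_0^\sigma G\,F''(X_k)\,dt\lesssim\delta^{1-\eta}\Big(G_0+\mathbb E\int_0^\sigma I_t\,dt\Big)\lesssim\delta^{1-\eta}G_0 .$$

*Step 3: proof of (5.3) when $G_0\ge\varepsilon\delta$.* Here $\varepsilon\le q\wedge(1-q)$ is a constant that will be fixed in Step 4. We have $a_0\vee b_0\ge\varepsilon\delta$. For each $t$, comparison with a solution started from $0$ shows that the events $\{a_t>0\}$ and $\{b_t\ge\sqrt t\}$ have probability at least some $p_0>0$.

Choose $\varepsilon'$ so small that the event $E=\{\sup_{t\le2\varepsilon'\delta^2}|\mathbf B_t|\le\varepsilon\delta/2\}$ has probability at least $1-p_0/2$. Let $t\in[\varepsilon'\delta^2,2\varepsilon'\delta^2]$. If $b_0\ge\varepsilon\delta$, consider $E\cap\{a_t>0\}$. Otherwise consider $E\cap\{b_t\ge\sqrt t\}$. In both cases the event has probability at least $p_0/2$, and on it $I_t=1$ and $b_t\gtrsim b_0+\delta\ge G_0$. This gives (5.3).

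*Step 4: proof of (5.3) when $G_0<\varepsilon\delta$.* Now $a_0,b_0\le\delta$. Let $H_x$ be the hitting time of $0$ by a standard Brownian motion from $x$. Since the particles are ordered, for $t\le\delta^2$ we have
$$\mathbb EI_t=\mathbb P[z_{k+1}(t)>0]-\mathbb P[z_k(t)>0]=(1-q)\,\mathbb P[H_{b_0}>t]+q\,\mathbb P[H_{a_0}>t]\gtrsim G_0/\delta .$$
Hence $\mathbb EG_{\delta^2}^2\ge\varepsilon_1G_0\delta$, with $\varepsilon_1$ independent of $\varepsilon$. Fix $\varepsilon\le\varepsilon_1/2$, and let $T$ be the time at which $G$ hits $\varepsilon\delta$. Then
$$\mathbb EG^2_{\delta^2}\le\varepsilon\delta G_0+C\delta^2\,\mathbb P[T\le\delta^2],$$
so $\mathbb P[T\le\delta^2]\gtrsim G_0/\delta$.

Let $\sigma'$ be the exit time of $\mathbf B$ from the disk of radius $\frac12$, and put $\tau=\sigma'\wedge T\wedge\delta^2$. By Itô's formula and the bound $\mathbb EG_\tau^2\le\delta G_0$,
$$\mathbb E\big[G_\tau|\mathbf B_\tau|^2\big]\le2\delta^2G_0+C\,\mathbb E\int_0^\tau I_t\,dt\lesssim\delta G_0 .$$
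By optional stopping,
$$\mathbb P[\sigma'\le T\le\delta^2]\le\frac{\mathbb E[G_\tau;\,\tau=\sigma']}{\varepsilon\delta}\lesssim G_0 .$$
So for small $\delta$ we have $\mathbb P[T\le\delta^2,\ T<\sigma']\gtrsim G_0/\delta$.

The gap is constant while both particles are strictly on the same side of $0$. Therefore $z_k(T)\le0\le z_{k+1}(T)$, and $a_T\le\delta$. Step 3, applied from time $T$, contributes at least a constant times $\delta$. It only uses paths on which $\mathbf B$ moves by at most $\frac12$, so the time $\sigma$ is not reached. This proves (5.3). ∎

*Proof of the lower bound in Proposition 5.1.* By Lemma 5.2 we can fix $\lambda$ so large that the loss term in (5.1) is at most $\mathbb E\int_0^\infty e^{-\lambda t}\lambda\Delta\,dt$. Since $\Delta\le1$, the quantity (5.1) is then at least
$$\vartheta_0\,\mathbb E\int_0^\zeta e^{-\lambda t}|z_0(t)|^{-\eta}dt-\mathbb E[e^{-\lambda\zeta}].$$
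The last term is the probability that $\zeta$ occurs during this step. Over all steps, these probabilities sum to at most $1$. Since $\Phi_n\le N\le\Lambda_n$, we get
$$m_n\ge\mathbb E\Phi_n\ge\vartheta_0\,\mathbb E\int_0^{\tau_n\wedge\zeta}|z_0(t)|^{-\eta}dt-1 .$$
Start from $z_0(0)=-\sqrt n$. With probability bounded below, $\tau_n\ge n/2\lambda$ and $|L|\le\sqrt n/2$ on $[0,n/2\lambda]$. On this event the integral is at least a constant times $n^{1-\eta/2}$. As $m_n\ge1$, we conclude that $m_n\gtrsim n^{A(c)}$. ∎

### 5.3 The choice of test triples

*Proof of Theorem 1.1.* We have $w_0^2=(\xi_0+\rho)^2+1-\rho^2$, so $|c_2|<1$. Also $c_2-c_1=(\xi_0+2\rho)/2w_0$. In the thin regime this gives $0<c_1\le c_2<1$. In the thick regime we have $c_2\le c_1$ and $0<c_4\le c_3<1$. So all arguments of $A$ in (1.2) lie in $(0,1)$.

For a triple $(\rho,\xi_0,c)$ we have $d_-=2w_0^2(c_1-c)$ and $d_+=2w_0^2(c_2-c)$. For a triple $(-c,2c,c)$ we have $w=1$ and $d_\pm=0$. Hence each triple in the following table is of the indicated kind, provided its last entry lies in $(0,1)$.

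| regime | lower triples | upper triples |
|---|---|---|
| thin | $(\rho,\xi_0,c_2)$, $(-c_4,2c_4,c_4)$ | $(\rho,\xi_0,c_1)$, $(-c_3,2c_3,c_3)$ |
| thick | $(\rho,\xi_0,c_1)$, $(-c_3,2c_3,c_3)$ | $(\rho,\xi_0,c_2)$, $(-c_4,2c_4,c_4)$ |

In each cell, choose the triple whose last entry appears in (1.2). Proposition 5.1 gives $n^{\alpha_-}\lesssim m_n\lesssim n^{\alpha_+}$, and in particular $\alpha_-\le\alpha_+$. Lemma 2.2 transfers both bounds to $\sigma_n$. ∎

*Proof of Corollary 1.2.* For small $q$, both exponents lie between $A(c_1)$ and $A(c_4)$, in either regime. Uniformly in $\rho$, we have $c_1,c_4=\frac q2+O(q^2)$. Since $A(c)=1-\frac{2c}\pi+O(c^2)$, the first claim follows.

If $q\ge\frac23$, then $\xi_0\ge2$ and the parameters are thin. For $\rho<0$ this gives $A(c_2)\le\alpha_-\le\alpha_+\le A(c_3)$. As $\rho\to-1$, both $1-c_2^2=(1-\rho^2)/w_0^2$ and $1-c_3^2$ are of order $1+\rho$. The second claim follows from $A(c)-\frac12\asymp\sqrt{1-c^2}$. ∎
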